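\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathcal{D}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wc}{\overline{W}}

\title{Tight lower bounds for succinct string dictionary look-up with mismatches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dictionary look-up with $k$ mismatches one stores $d$ strings of length $m$ so as to report those within Hamming distance $k$ of a query. Gawrychowski, Landau, and Starikovskaya (MFCS 2018) achieve query time $\Oh(m/w+\log^k d+occ)$, where $w$ is the word size and $occ$ is the number of answers. For unbounded $k$, Minsky and Papert conjectured that a query has to read a large part of the memory. Known cell-probe lower bounds, however, are at most linear in $m$. We prove nearly tight cell-probe lower bounds for adaptive, randomised data structures whose size exceeds the information-theoretic minimum by a small number $r$ of bits. For constant $k$ and $r\le d/\log^{k+4}d$, a query needs $\log^{k-o(1)}d$ probes, already for binary strings of length $\Oh(\log d)$. For every $k=o(\log d)$ and $r\le d^{1-\Omega(1)}$, trying all strings within distance $k$ is essentially optimal. Finding the closest string needs $d/((r+1)(mw)^{\Oh(1)})$ probes when $m\ge\log^2 d$, which confirms the low-redundancy case of the conjecture. Finding a $c$-approximately closest string needs $\min\{d^{(2c-1)/c^2},d/(r+1)\}/d^{o(1)}$ probes, and the exponent $(2c-1)/c^2$ is exact for random dictionaries.
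\end{abstract}

\section{Introduction}\label{sec:introduction}

Searching a collection of strings for those that resemble a query is one of the oldest data structure problems. Minsky and Papert~\cite[Section 12.7]{MP} asked in 1969 how much of the memory such a search must inspect. They observed that for exact matches a little extra space makes the search very fast. They conjectured that for best matches extra space helps very little, and that a large part of the memory has to be read. We study the two standard forms of their question for the Hamming distance.

\textbf{Dictionary look-up with $k$ mismatches.} Store a set of $d$ strings of length $m$, the dictionary. A query is a string of length $m$, and its answer is the list of dictionary strings at distance at most $k$ from it.

\textbf{$c$-approximate best match.} The dictionary and the queries are the same. A valid answer is any dictionary string whose distance from the query is at most $c$ times the smallest one. The case $c=1$ is the best match problem.

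Write $w$ for the word size and $occ$ for the number of reported strings. The $k$-errata tree of Cole, Gottlieb, and Lewenstein~\cite{CGL} takes $\Oh(md+d\log^k d)$ words and spends about $\log^k d$ time on a query, apart from reading the query and writing the answer. Later work concentrated on space. Belazzougui and Venturini~\cite{BV} and Chan and Lewenstein~\cite{CL} gave compressed solutions for $k=1$. For general $k$ and constant-size alphabets, Gawrychowski, Landau, and Starikovskaya~\cite{GLS} obtained query time $\Oh(m/w+\log^k d+occ)$ in $2mdH_q+o(md)+\Oh(wd\log^k d)$ bits, where $H_q$ is the $q$-th order empirical entropy of the concatenated dictionary. For the related problem of text indexing, Kociumaka and Radoszewski~\cite{KR} removed one logarithm from the space, and Bibbens, Borevitz, and McCauley~\cite{BBM} reached linear space with slower queries. None of these results reduces the term $\log^k d$. By contrast, for $k=0$ Yu~\cite{Yu} achieves constant expected time with only $\log^{\Oh(1)}d$ bits above the information-theoretic minimum.

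Two lines of lower bounds are closest to ours. The first is in the cell-probe model, which charges only for memory accesses and thus applies to all algorithms~\cite{BR,PT,PTW08,PTW10,WY}. Its bounds on the query time are at most linear in $m$. The second obtains higher bounds by restricting how the data structure works. Cohen-Addad, Feuilloley, and Starikovskaya~\cite{CFS} showed that on a pointer machine the time or the space is exponential in $k$, for $k$ between $\Theta(\sqrt{\log d})$ and $o(\log d)$. (They also proved a conditional bound for $k=\Theta(\log d)$.) Andoni, Laarhoven, Razenshteyn, and Waingarten~\cite{ALRW} solved $c$-approximate search in near-linear space and time $d^{(2c-1)/c^2+o(1)}$, and showed that this is optimal among data structures that scan explicit lists of points.

\subsection{Our contribution and techniques}

We place no restriction on how the data structure works, and instead limit its \emph{redundancy} $r$, the number of bits it uses beyond the minimum needed to store the dictionary. In this setting we determine the cell-probe complexity of dictionary look-up up to lower-order factors. All the bounds hold for binary strings and for randomised algorithms with constant error.

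Let $V=\sum_{i\le k}\binom mi$ be the number of strings within distance $k$ of a query. For every $k=o(\log d)$ and a suitable $m=(1+o(1))\log d$, we show that a query needs
\[
\min\bigl\{V^{1-o(1)},\ d/((r+1)\log^{\Oh(1)}d)\bigr\}
\]
probes (Theorem~\ref{th:mismatches}). The first term is matched by looking up all $V$ strings in Yu's dictionary. For constant $k$, $w=\Oh(\log d)$ and $r\le d/\log^{k+4}d$, the bound is $\log^k d$ up to a power of $\log\log d$. It extends to the edit distance, to entropy-bounded dictionaries, and to text indexes (Corollary~\ref{cor:variants}).

For best match with $m\ge\log^2 d$, we show that the number $t$ of probes satisfies $t(r+1)\ge d/(mw)^{\Oh(1)}$ (Theorem~\ref{th:bestmatch}). If $m$, $w$ and $r$ are polylogarithmic in $d$, then a scan of the whole memory is optimal up to a polylogarithmic factor, as Minsky and Papert predicted. For a constant approximation factor $c$, the same theorem gives $t\ge\min\{d^{(2c-1)/c^2},d/(r+1)\}/d^{o(1)}$. To our knowledge, these are the first cell-probe lower bounds for either problem that are superpolynomial in $m$.

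Our bounds need the redundancy to be below one bit per string. They therefore do not apply to the $k$-errata tree or to the data structure of~\cite{GLS}, and the conjecture of Minsky and Papert remains open for large redundancy. For approximate search some limit on the redundancy is necessary, because McCauley~\cite{McCauley} beats the exponent $(2c-1)/c^2$ in space $d^{1+o(1)}$.

All the results come from one reduction, Theorem~\ref{th:partition}. It says that a fast data structure with small redundancy yields a partition of $\{0,1\}^m$ into small parts that often keeps nearby strings together. The difficulty is that the probes are adaptive. In Section~\ref{sec:trees} we prove a concentration inequality for adaptive decision trees that loses only a polylogarithmic factor in the depth. In Section~\ref{sec:partition} we use it to prove the reduction. In Section~\ref{sec:bounds} we combine the reduction with isoperimetric inequalities, which show that such partitions do not exist.

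\subsection{Related work}

Trade-offs between time and redundancy were proved for other problems by G\'al and Miltersen~\cite{GM}, Golynski~\cite{Golynski}, and P\u{a}tra\c{s}cu and Viola~\cite{PV}. From this line of work, and from Viola's connection to sampling~\cite{Viola} (see~\cite{AGMRS} for recent progress), we take two ideas: a succinct memory is close to uniform, and frequently probed cells can be made public. The use of expansion in cell-probe lower bounds is due to Panigrahy, Talwar, and Wieder~\cite{PTW08,PTW10}. We spread the redundancy over many independent searches, as is done with advice in lower bounds for function inversion (see e.g.~\cite{CGLQ}), and our marked cells resemble the distinguished points used in that area.

For non-adaptive trees, the role of our inequality is played by the tail bound for read-$k$ families~\cite{GLSS}. Beck, Impagliazzo, and Lovett~\cite{BIL} proved concentration for shallow adaptive trees in which each bit is rarely read on average over the inputs. For deep trees that hypothesis is too weak, as the examples of Benjamini, Schramm, and Wilson~\cite{BSW} show. We assume instead that each bit is rarely read on the input at hand. One step of our proof is an entropy analogue of the degree-one case of an inequality of Schramm and Steif~\cite{SS}.

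\section{Preliminaries}\label{sec:preliminaries}

All strings are binary, $\oplus$ denotes bitwise XOR, and $\log$ is the binary logarithm. Entropy $H$ and mutual information $I$ are measured in bits, except in the proof of Lemma~\ref{lm:spread}.

A \emph{data structure} maps the dictionary to a memory $M\in\{0,1\}^N$, which is divided into cells of at most $w$ bits. A query is answered by adaptively probing at most $t\ge1$ cells, and computation is free. We may assume that the algorithm never probes a cell twice, and that it stops within $t$ probes on every $M\in\{0,1\}^N$. The preprocessing and the queries share a free random string. For every dictionary and query, the answer must be correct with probability at least $2/3$. We use this guarantee only for queries that match exactly one dictionary string. Hence the lower bounds allow any dependence of the time on $occ$, and by Markov's inequality they also hold for expected time.

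We require that $M$ and the random string determine the dictionary, and we define the \emph{redundancy} as $r=N-\log\binom{2^m}{d}$. We also allow the variant in which the dictionary is an ordered list of distinct strings and a query returns positions in the list. In that variant $r=N-\log\bigl(d!\binom{2^m}{d}\bigr)$. The \emph{name} of a dictionary string is the string itself in the first variant and its position in the second.

Throughout, $\D=(X_1,\dots,X_d)$ is a uniformly random list of distinct strings of length $m$. In both variants, once the random string is fixed, $M$ is a function of $\D$ and $H(M)\ge N-r$.

\begin{definition}
A \emph{noise} is a distribution $\nu$ on $\{0,1\}^m$. A deterministic data structure \emph{decodes} $\nu$ if, with probability at least $1/2$ over $\D$, a uniform index $i$ and $e\sim\nu$, its output on the query $X_i\oplus e$ is the name of $X_i$.
\end{definition}

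The next fact follows by averaging over the random string, since $\frac23\cdot\frac34=\frac12$.

\begin{fact}\label{fct:decode}
Suppose that with probability at least $3/4$ the only valid answer to $X_i\oplus e$ is the name of $X_i$. Then every data structure for the problem decodes $\nu$ for some value of its random string.
\end{fact}

\begin{definition}
Let $x\in\{0,1\}^m$ be uniform and $e_1,\dots,e_\ell\sim\nu$, all independent. For $\mu>0$, consider the families of pairwise disjoint subsets of $\{0,1\}^m$ of size at most $\mu2^m$ each. The \emph{collision probability} $\phi_\ell(\mu)$ is the maximum, over these families, of the probability that $x\oplus e_1,\dots,x\oplus e_\ell$ all lie in the same member of the family.
\end{definition}

We need two standard facts about entropy. The first is Shearer's lemma.

\begin{lemma}[\cite{Shearer}]\label{lm:shearer}
Let $S\subseteq\{1,\dots,d\}$ be a random set that is independent of $(\D,Y)$ and contains each index with probability at least $\pi$. Then $H((X_i)_{i\in S}\mid S,Y)\ge\pi H(\D\mid Y)$.
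\end{lemma}

For the second, consider two joint distributions of a pair $(Y,U)$, called real and ideal. Let $\KL(U\mid Y)$ be the Kullback--Leibler divergence of the real conditional distribution of $U$ from the ideal one, averaged over the real distribution of $Y$.

\begin{fact}\label{fct:transfer}
Suppose that an event determined by $(Y,U)$ has ideal conditional probability at most $\delta<1$ for every value of $Y$. Then its real probability is at most $(\KL(U\mid Y)+1)/\log(1/\delta)$.
\end{fact}

Indeed, if the real conditional probability is $p$, then by data processing the conditional divergence is at least $p\log(1/\delta)-1$. It remains to average over $Y$.

\section{Decision trees: Spread inputs are rare}\label{sec:trees}

A \emph{randomised decision tree} draws coins $\omega$ from a distribution $\lambda$ with finite support. It then adaptively reads bits of its input, and accepts or rejects.

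\begin{definition}\label{def:spread}
An input $M$ is \emph{$(\alpha,\theta)$-spread} if there is a distribution $\lambda_M$ on the coins such that:
\begin{enumerate}
\item $\lambda_M(\omega)\le e^{\alpha}\lambda(\omega)$ for every $\omega$;
\item With coins drawn from $\lambda_M$, the tree always accepts $M$;
\item With coins drawn from $\lambda_M$, each bit of $M$ is read with probability at most $\theta$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lm:spread}
Suppose that a randomised decision tree reads at most $T$ bits and accepts a uniformly random input with probability at most $e^{-\beta}$, where $\beta\ge0$. If a fraction $\delta>0$ of the inputs is $(\alpha,\theta)$-spread, then for every $0<\eps\le1$,
\[
\sqrt{\beta}\ \le\ \sqrt{\alpha+\eps T}+\sqrt{\theta\ln(1/\delta)}\cdot\ln(1/\eps).
\]
\end{lemma}

\subparagraph{Intuition.} A spread input is accepted with probability at least $e^{-\alpha}$, and no single bit is responsible for this. The lemma says that if $\alpha$ is a little smaller than $\beta$, then such inputs are exponentially rare in $1/\theta$. We take a random spread input and an accepting run on it, and reveal the input bits in random order. The surprise of the run starts at $\beta$ or more and ends at $\alpha$ or less. Each time the number of unrevealed bits halves, the square root of the surprise drops by $\Oh(\sqrt{\theta\ln(1/\delta)})$. After logarithmically many halvings almost all bits of the run are known.

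\begin{proof}
In this proof the inputs are vectors in $\{-1,1\}^N$ and entropy is measured in nats. A \emph{run} $z$ consists of coins $\omega$ and a leaf of the deterministic tree that they define. Let $\lambda(z)=\lambda(\omega)$, let $R(z)$ be the set of positions read, and let $z_j$ be the value read at $j\in R(z)$.

Let $M$ be a uniformly random spread input, so that $H(M)=N\ln2-\Delta$ for $\Delta=\ln(1/\delta)$. Let $Z$ be the run on $M$ with coins drawn from $\lambda_M$, and write $R=R(Z)$. For a set $W$ of positions with complement $\Wc$, define
\[
F(W)=\E\ln\frac{\Pr[Z\mid M_{\Wc}]}{\lambda(Z)\,2^{-|R\cap W|}}
=-H(Z\mid M_{\Wc})+\E|R\cap W|\cdot\ln 2-\E\ln\lambda(Z).
\]
The run $Z$ is accepting, and the numbers $\lambda(z)2^{-|R(z)|}$ sum to at most $e^{-\beta}$ over the accepting runs. By Jensen's inequality this gives the first bound below. The second follows from $H(Z\mid M_{\Wc})\ge H(Z\mid M)$ and $\Pr[Z\mid M]\le e^\alpha\lambda(Z)$.
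\begin{equation}\label{eq:ends}
F(\{1,\dots,N\})\ge\beta,\qquad F(W)\le\alpha+\E|R\cap W|.
\end{equation}

\emph{Revealing one bit.} Fix $W$. For $j\in W$, let $b_j=\E[M_j\mid M_{\Wc}]$ and $c_j=\ln\frac{2}{1+b_jM_j}$, so that $H(M_j\mid M_{\Wc})=\E c_j$. Condition on $Z$ and $M_{\Wc}$. If $j\in R$, then $M_j$ is determined. Otherwise its entropy is at most the conditional mean of $c_j$, by Gibbs' inequality. Hence $H(M_j\mid Z,M_{\Wc})\le\E[\one_{j\notin R}\,c_j]$, and so $I(Z;M_j\mid M_{\Wc})\ge\E[\one_{j\in R}\,c_j]$. It follows that
\begin{equation}\label{eq:onebit}
\begin{aligned}
F(W)-F(W\setminus\{j\})&=\Pr[j\in R]\ln2-I(Z;M_j\mid M_{\Wc})\\
&\le\E[\one_{j\in R}\ln(1+b_jM_j)]\ \le\ \E[\one_{j\in R}\,b_jM_j].
\end{aligned}
\end{equation}

\emph{Summing over the bits.} Fix $\eta\ge0$ and condition on $M_{\Wc}$. Consider a random input that equals $M_{\Wc}$ outside $W$, and whose bits $j\in W$ independently take the value $s=\pm1$ with probability $e^{\eta b_js}/(2\cosh(\eta b_j))$. Run the tree on it with coins from $\lambda$. A run $z$ consistent with $M_{\Wc}$ then has probability
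\[
\lambda(z)\,2^{-|R(z)\cap W|}\prod_{j\in R(z)\cap W}\frac{e^{\eta b_jz_j}}{\cosh(\eta b_j)}.
\]
The divergence of the conditional distribution of $Z$ from this distribution is non-negative. We average over $M_{\Wc}$ and use $\ln\cosh y\le y^2/2$ to obtain
\begin{equation}\label{eq:tilt}
F(W)\ \ge\ \eta\sum_{j\in W}\E[\one_{j\in R}\,b_jM_j]-\frac{\eta^2}{2}\sum_{j\in W}\E[\one_{j\in R}\,b_j^2].
\end{equation}
For $\eta=0$ this shows $F(W)\ge0$. Each $b_j$ is a function of $M$, and $\Pr[j\in R\mid M]\le\theta$, so the last sum is at most $\theta\sum_{j\in W}\E b_j^2$. By Pinsker's inequality and subadditivity of entropy,
\[
\frac12\sum_{j\in W}\E b_j^2\le\sum_{j\in W}\bigl(\ln2-H(M_j\mid M_{\Wc})\bigr)\le|W|\ln2-H(M_W\mid M_{\Wc})\le\Delta .
\]
Together with \eqref{eq:onebit} and \eqref{eq:tilt}, this gives for every $\eta>0$
\begin{equation}\label{eq:sum}
\sum_{j\in W}\bigl(F(W)-F(W\setminus\{j\})\bigr)\le F(W)/\eta+\eta\theta\Delta .
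\end{equation}

\emph{Interpolation.} Let $f(p)$ be the mean of $F(W)$ when $W$ contains each position independently with probability $p$. This is a polynomial in $p$, and $pf'(p)$ is the mean of the left-hand side of~\eqref{eq:sum}. We average \eqref{eq:sum} and then optimise $\eta$, which gives $pf'(p)\le2\sqrt{\theta\Delta f(p)}$. Thus for every $\xi>0$ the derivative of $\sqrt{f+\xi}$ is at most $\sqrt{\theta\Delta}/p$. Integrating over $[\eps,1]$ and letting $\xi\to0$, we get $\sqrt{f(1)}\le\sqrt{f(\eps)}+\sqrt{\theta\Delta}\ln(1/\eps)$. By \eqref{eq:ends}, $f(1)\ge\beta$ and $f(\eps)\le\alpha+\eps T$.
\end{proof}

To apply the lemma we need runs that rarely read the same bit. We will obtain them by stopping the queries at a few well-chosen cells. Given a set $S$ of cells, the \emph{prefix} of a sequence of cells is the part strictly before its first element of $S$, or the whole sequence if it has none.

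\begin{lemma}\label{lm:stop}
Consider at most $L$ sequences of at most $t$ distinct cells each, and let $K\ge1$. There is a set $S$ of at most $2L\log(2t)/K$ cells such that every cell occurs in at most $K$ prefixes.
\end{lemma}
\begin{proof}
Start with $S=\emptyset$. Call a cell \emph{crowded} if it occurs in more than $K$ prefixes. If a prefix contains $j$ crowded cells, call the first $\lceil j/2\rceil$ of them \emph{early} in it. The potential of this prefix is the number of binary digits of $j$, which is zero for $j=0$. The total potential is initially at most $L\log(2t)$.

At least half of all occurrences of crowded cells are early. So if a crowded cell exists, then some crowded cell is early in more than $K/2$ prefixes. We add it to $S$. Prefixes only get shorter, so no cell becomes crowded and no potential grows. Where the added cell was early, $j$ drops to at most $\lfloor j/2\rfloor$ and the potential drops by at least one. The process therefore ends after at most $2L\log(2t)/K$ steps.
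\end{proof}

\section{From succinct data structures to partitions}\label{sec:partition}

This section is devoted to the following reduction.

\begin{theorem}\label{th:partition}
There is an absolute constant $C$ with the following property. Suppose that a deterministic data structure with $t$ probes and $H(M)\ge N-r$ decodes a noise $\nu$. For an integer $\ell\ge2$, let
\[
h=m-\log d,\qquad \Lambda=\lceil C+\ell+h+\log(tw)\rceil,\qquad \mu=\Lambda^{33}m^2w\,t/d .
\]
Then $\mu(r+1)>1$ or $\phi_\ell(\mu)\ge1/(t\Lambda^{12\ell})$.
\end{theorem}

\subparagraph{Intuition.} Mark each cell with probability about $1/t$, and map a query to the first marked cell that it probes, or to its output if there is none. For any fixed memory, this partitions the queries. If $\phi_\ell(\mu)$ is much smaller than $1/t$, then noisy copies of a random string land in one small part with probability much smaller than $1/t$. Noisy copies of a dictionary string behave differently. They have the same answer, so their searches must meet, at the latest at the output, and the meeting place is marked with probability about $1/t$. Lemma~\ref{lm:stop} chooses the meeting places so that the searches hardly overlap before reaching them. The memory is then a spread input, and Lemma~\ref{lm:spread} says that this is too rare an event for a memory with small redundancy.

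\medskip
Assume for a contradiction that $\mu(r+1)\le1$ and $\phi_\ell(\mu)<\phi_0$, where $\phi_0=1/(t\Lambda^{12\ell})$. We use without further comment that $\Lambda\ge C$ is large. Set
\[
L=\Lambda^{10},\qquad B=mL^2,\qquad u=\lceil\Lambda^2/\mu\rceil,\qquad n=8u,\qquad a=\ln(t\Lambda^{11\ell}).
\]
Since $\mu\le1$, we have $u\le2\Lambda^2/\mu$, and hence $2Bn\le32d/(\Lambda^{11}mwt)$. This and the definitions give
\begin{equation}\label{eq:params}
2Bn(m+Ltw)\le d,\qquad r\le n,\qquad a+2\le\ln(1/\phi_0)\le\Lambda^2 .
\end{equation}

\subsection{Real and ideal experiments}

A \emph{trial} picks a string $x$ and independent vectors $e_1,\dots,e_L\sim\nu$, and runs the $L$ queries $x\oplus e_1,\dots,x\oplus e_L$. Its \emph{input} is $(x,e_1,\dots,e_L)$. Its \emph{transcript} is the input together with the contents of all probed cells. We perform $2B$ rounds of $n$ trials each, all on the same memory. In the \emph{real} experiment, $M$ is built from $\D$, and each trial takes $x=X_i$ for a fresh uniform index $i$. In the \emph{ideal} experiment, $M$ is uniform in $\{0,1\}^N$, and each trial takes a fresh uniform $x\in\{0,1\}^m$.

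For a given round, let $v$ be its inputs, $\tau$ its transcripts, and $Y$ the transcripts of all earlier rounds. The cells probed in $Y$ are \emph{public} and the other cells are \emph{hidden}. In the ideal experiment $v$ is independent of $Y$, and given $(Y,v)$ the bits of the hidden cells are uniform.

\begin{lemma}\label{lm:close}
One of the last $B$ rounds satisfies $\KL(\tau\mid Y)\le n(2h+1)$ and $\KL(v\mid Y)\le4n$.
\end{lemma}
\begin{proof}
Let $\mathbf{x}$ be the list of the strings picked in all $2Bn$ trials. In the real experiment, $H(M)\ge N-r$ and $H(\mathbf{x}\mid M)\ge H(\mathbf{x}\mid\D)=2Bn\log d$. So the divergence of $(M,\mathbf{x})$ from the uniform distribution is at most $r+2Bnh$. In both experiments the transcripts are the same randomised function of $(M,\mathbf{x})$, so their divergence obeys the same bound. By the chain rule, one of the last $B$ rounds has $\KL(\tau\mid Y)\le r/B+2nh\le n(2h+1)$.

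The second inequality holds in every round. The noise vectors are independent of $\D$, and given them, $Y$ takes at most $2^{2Bn(m+Ltw)}\le2^d$ values. Also, $H(\D)\ge d(m-\log e)$. Therefore $H(\D\mid Y)\ge d(m-3)$. The indices picked in the round are independent of $(\D,Y)$, and each index is picked with probability $1-(1-1/d)^n\ge(n/d)(1-n/d)$. By Lemma~\ref{lm:shearer}, the entropy of the $n$ strings of the round given $Y$ is at least
\[
n(1-n/d)(m-3)\ge nm-3n-n^2m/d\ge nm-4n .
\]
In the ideal experiment these strings are uniform given $Y$. The noise vectors of the round are fresh in both experiments and add no divergence.
\end{proof}

From now on we fix this round.

\subsection{The collision test}

For each value of $(Y,v)$ we define a randomised decision tree, the \emph{test}, whose input is the bits of the hidden cells. Its coins make three choices:
\begin{enumerate}
\item A uniformly random set $J$ of $u$ trials of the round;
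\item For each trial in $J$, a uniformly random set of $\ell$ of its $L$ queries;
\item A set of \emph{marked} cells, which contains each hidden cell independently with probability $1/(t+1)$.
\end{enumerate}
The test simulates each selected query, taking the contents of public cells from $Y$, and stops it just before its first probe to a marked cell. The \emph{exit} of the query is that cell. If the query probes no marked cell, its exit is its output. We regard cells and outputs as different objects. The test accepts if, for each trial in $J$, the $\ell$ selected queries have the same exit, and these $u$ exits are pairwise distinct. It reads at most $T=u\ell tw$ bits.

We call $(Y,v)$ \emph{typical} if its test accepts a uniformly random input with probability at most $e^{-(a+2)u}$.

\begin{lemma}\label{lm:ideal}
In the ideal experiment, for every value of $Y$, the pair $(Y,v)$ fails to be typical with probability at most $\Lambda^{-u}$.
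\end{lemma}
\begin{proof}
Fix $Y$, the hidden bits and the coins, so that only $v$ is random. The exit is now a function of the query string, and it partitions $\{0,1\}^m$. Call a part small if it has at most $\mu2^m$ elements. At most $1/\mu\le u/\Lambda^2$ parts are not small. If the test accepts, the exits are distinct, so for at least $u-u/\Lambda^2$ trials in $J$ the selected queries lie in a common small part. For different trials these events are independent, and each has probability at most $\phi_\ell(\mu)<\phi_0$. By a union bound over the subsets of $J$ and by \eqref{eq:params}, the test accepts with probability at most
\[
2^u\phi_0^{\,u-u/\Lambda^2}\le(2e\phi_0)^u\le(2e/\Lambda^2)^u e^{-au}.
\]
We average over the hidden bits and the coins, and apply Markov's inequality to $v$. The pair $(Y,v)$ fails to be typical with probability at most $(2e^3/\Lambda^2)^u\le\Lambda^{-u}$.
\end{proof}

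\begin{lemma}\label{lm:real}
Let $\theta=512/\Lambda^6$. In the real experiment, with probability at least $1/6$, the hidden part of $M$ is an $(au,\theta)$-spread input of the test.
\end{lemma}
\begin{proof}
\emph{Bundles.} Call a query \emph{correct} if it outputs the name of the string picked by its trial. Call a trial \emph{successful} if at least $L/4$ of its queries are correct. The expected fraction of correct queries is at least $1/2$, so a trial is successful with probability at least $1/3$.

Consider a successful trial of the round. For each correct query, list the hidden cells it probes, in order. We apply Lemma~\ref{lm:stop} to these sequences with $K=32\Lambda^2$, and obtain a set $S$ of at most $L/(16\Lambda)$ cells. The \emph{end} of a correct query is its first cell in $S$, or its output if there is none. There are at most $|S|+1$ different ends. We group the correct queries into disjoint \emph{bundles} of $\ell$ queries with a common end. At most $\ell(|S|+1)\le L/8$ queries are left over, so there are at least $L/(8\Lambda)$ bundles. The bundles depend only on $\D$, $Y$ and this trial.

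\emph{Good trials.} We call a successful trial \emph{good} if:
\begin{enumerate}
\item No other trial of the round picks the same string;
\item No other trial of the round probes a cell that is the end of one of its bundles;
\item Each hidden cell that it probes is probed by at most $2\Lambda$ trials of the round.
\end{enumerate}
For a fixed $\D$, call a cell \emph{popular} if a trial probes it with probability more than $1/(100Ln)$. A trial probes at most $Lt$ cells, so by \eqref{eq:params} there are at most $100L^2nt\le100Ld\le100L\,2^m$ popular cells. At least $Bn$ trials precede the round, so a popular cell is hidden with probability at most $e^{-B/(100L)}=e^{-mL/100}$. Hence with probability at least $0.99$ no hidden cell is popular.

Condition on $\D$ and $Y$ for which this holds, and on one successful trial. The other trials of the round are still independent. The first condition fails with probability at most $n/d\le0.01$. The second fails with probability at most $Ln/(100Ln)=0.01$. The third fails only if one of at most $Lt$ hidden cells is probed by $2\Lambda$ other trials. As $t\le2^\Lambda$, this has probability at most $Lt\,(100L)^{-2\Lambda}\le0.01$.

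Thus each trial of the round is good with probability at least $1/3-0.04>0.29$. It follows that at least $u=n/8$ trials are good with probability at least $(0.29-1/8)/(7/8)>1/6$.

\emph{The distribution of the coins.} Suppose that at least $u$ trials are good. We define $\lambda_M$ as follows. Let $J$ be the first $u$ good trials. For each of them, select a uniformly random bundle. Draw the marks from their usual distribution, conditioned on the following event: all ends of the selected bundles that are cells are marked, and no cell in the prefixes of the selected queries is marked. No end lies in one of these prefixes. Within a trial this holds because prefixes avoid $S$, and across trials it holds by the second condition. The event therefore has probability at least
\[
(t+1)^{-u}\bigl(1-\tfrac1{t+1}\bigr)^{u\ell t}\ge(2te^{\ell})^{-u}.
\]
We now check the three properties of Definition~\ref{def:spread}. First,
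\[
\frac{\lambda_M(\omega)}{\lambda(\omega)}\le\binom nu\binom L\ell^{u}(2te^\ell)^u\le\bigl(8e\cdot L^\ell\cdot2te^\ell\bigr)^u\le(t\Lambda^{11\ell})^u=e^{au}.
\]
Second, the exit of each selected query is the end of its bundle. The ends of different trials in $J$ are distinct, by the first condition for outputs and by the second condition for cells. So the test accepts. Third, the test reads only the prefixes of the selected queries. A hidden cell is probed by at most $2\Lambda$ trials in $J$, and in each of them it lies in the prefixes of at most $K$ bundles. It is therefore read with probability at most $2\Lambda\cdot K\cdot8\Lambda/L=\theta$.
\end{proof}

\subparagraph{Analysis.} Let $\mathcal{S}$ be the event that the hidden part of $M$ is $(au,\theta)$-spread. Whatever its coins, the test reads only cells that the round probes. So $\mathcal{S}$ is determined by $(Y,\tau)$.

For a typical pair $(Y,v)$, let $\delta$ be the fraction of spread inputs. If $\delta>0$, we apply Lemma~\ref{lm:spread} with $\alpha=au$, $\beta=(a+2)u$ and $\eps=1/(\ell tw)$. Then $\eps T=u$ and $\ln(1/\eps)\le\Lambda$, and by \eqref{eq:params},
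\[
\Lambda\sqrt{\theta\ln(1/\delta)}\ \ge\ \sqrt u\,\bigl(\sqrt{a+2}-\sqrt{a+1}\bigr)\ \ge\ \frac{\sqrt u}{2\Lambda}.
\]
Hence $\delta\le e^{-u\Lambda^2/2048}$. For every $Y$, this bounds the ideal probability that $(Y,v)$ is typical and $\mathcal{S}$ holds. We transfer this bound and that of Lemma~\ref{lm:ideal} to the real experiment, using Fact~\ref{fct:transfer} and Lemma~\ref{lm:close}:
\[
\Pr[\mathcal{S}]\le\Pr[\text{not typical}]+\Pr[\text{typical and }\mathcal{S}]
\le\frac{4n+1}{u\log\Lambda}+\frac{2048\,(n(2h+1)+1)}{u\Lambda^2}.
\]
As $n=8u$ and $h\le\Lambda$, the right-hand side is $\Oh(1/\log\Lambda)$. It is less than $1/6$ when $C$ is large enough. This contradicts Lemma~\ref{lm:real} and proves Theorem~\ref{th:partition}.

\section{Lower bounds for the query time}\label{sec:bounds}

It remains to choose the noise and to bound its collision probability.

\subsection{Look-up with $k$ mismatches}

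Recall that $V=\sum_{i\le k}\binom mi$. For $1\le k\le m$ we have $\max\{m,2^k\}\le V\le(em/k)^k$.

\begin{theorem}\label{th:mismatches}
Let $1\le k=o(\log d)$ and $w\le\log^{\Oh(1)}d$, and let $m$ satisfy $8dV\le2^m\le dV^{\Oh(1)}$. Every data structure for dictionary look-up with $k$ mismatches that has redundancy $r$ makes
\[
t\ \ge\ \min\Bigl\{V^{1-o(1)},\ \frac{d}{(r+1)\log^{\Oh(1)}d}\Bigr\}
\]
probes. If $k$ is constant, $w=\Oh(\log d)$ and $r=\Oh(d/\log^{k+4}d)$, then $t=\Omega\bigl(\log^k d/(\log\log d)^{k+24}\bigr)$.
\end{theorem}

The smallest $m$ with $2^m\ge8dV$ satisfies the hypothesis. Every $m$ that satisfies it is $(1+o(1))\log d$, because $k=o(m)$ implies $\log V=o(m)$. For $w=\Theta(m)$, Yu's dictionary~\cite{Yu} has redundancy $\log^{\Oh(1)}d$ and tests membership in constant expected time, so it answers a query with $\Oh(V)$ probes. The complexity is therefore $V^{1-o(1)}$ for all $r$ from $\log^{\Oh(1)}d$ up to $d/(V\log^{\Oh(1)}d)$.

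We use the following standard type of small-set expansion estimate. It is proved in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lm:walk}
Let $\nu$ be the distribution of the XOR of $k$ independent uniformly random unit vectors. If $\mu2^m=2^s$ with $s\ge0$, then $\phi_2(\mu)\le(2(s+k)/m)^k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:mismatches}]
Take $\nu$ from Lemma~\ref{lm:walk}. The string $X_i$ is within distance $k$ of $X_i\oplus e$. Each other dictionary string is within this distance with probability at most $V/(2^m-1)\le1/(4d)$. So Fact~\ref{fct:decode} applies, and we can use Theorem~\ref{th:partition} with $\ell=2$.

We may assume $t\le V$. As $V\ge m\ge\log d$, both $h$ and $\log(tw)$ are $\Oh(\log V)$. Hence $\Lambda=\Oh(\log V)$ and $\mu\le(t/d)\log^{\Oh(1)}d$. If $\mu(r+1)>1$, we obtain the second term of the minimum. Otherwise $\phi_2(\mu)\ge1/(t\Lambda^{24})$. Here $s=h+\log(\Lambda^{33}m^2wt)=\Oh(\log V)$ and $k\le\log V$, so Lemma~\ref{lm:walk} gives
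\begin{equation}\label{eq:final}
t\ \ge\ \frac{1}{\Lambda^{24}}\Bigl(\frac{m}{\Oh(\log V)}\Bigr)^k .
\end{equation}
Since $\log V\le k\log(em/k)$ and $m/k\to\infty$, we conclude that
\[
\log t\ge k\log(m/k)-k\log\log(em/k)-\Oh(k+\log\log V)\ge(1-o(1))\log V .
\]
Under the assumptions of the last claim, $V=\Theta(\log^k d)$ and $\Lambda=\Oh(\log\log d)$. Then $\mu(r+1)=\Oh(\Lambda^{33}/\log d)=o(1)$, so \eqref{eq:final} holds and gives the stated bound.
\end{proof}

\begin{corollary}\label{cor:variants}
Let $k$ be constant and $w=\Oh(\log d)$. For a suitable $m=(1+o(1))\log d$, each of the following data structures makes $\Omega(\log^k d/(\log\log d)^{k+24})$ probes:
\begin{enumerate}
\item A dictionary with redundancy $d/\log^{k+4}d$ that reports the strings within edit distance $k$ of a query;
\item A dictionary that stores the concatenation of its strings in $mdH_q+d/\log^{k+4}d$ bits, for any $q$, and reports the positions of the strings with at most $k$ mismatches;
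\item An index that stores a binary text of length $md$ in $md+d/\log^{k+4}d$ bits and reports the occurrences of a pattern of length $m$ with at most $k$ mismatches.
\end{enumerate}
\end{corollary}

The three cases need only small changes to the proof above, which we give in Appendix~\ref{sec:appendix}.

\subsection{Exact and approximate best match}

\begin{theorem}\label{th:bestmatch}
Consider a data structure for $c$-approximate best match with redundancy $r$ and $t$ probes.
\begin{enumerate}
\item If $c=1$ and $m\ge\log^2d$, then $t(r+1)\ge d/(mw)^{\Oh(1)}$.
\item If $c\ge1$ is constant, $m=\omega(\log d)$ and $m,w\le d^{o(1)}$, then $t\ge\min\{d^{(2c-1)/c^2},\,d/(r+1)\}/d^{o(1)}$.
\end{enumerate}
\end{theorem}

For $0<\rho<1$, let $\nu_\rho$ be the noise whose bits are independently equal to one with probability $(1-\rho)/2$, and let $T_\rho f(x)=\E_{e\sim\nu_\rho}f(x\oplus e)$. We use the Bonami--Beckner inequality, with norms taken under the uniform distribution.

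\begin{lemma}[see~\cite{ODonnell}]\label{lm:hyper}
For every $f\colon\{0,1\}^m\to\mathbb{R}$ and $\ell\ge1$, we have $\|T_\rho f\|_\ell\le\|f\|_{\kappa}$, where $\kappa=1+\rho^2(\ell-1)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:bestmatch}]
We may assume that $d$ is large and $t\le d$. Let $\xi=\sqrt{\ln(16d)/m}=o(1)$, $\rho=1-1/c+4\xi$, and $\nu=\nu_\rho$. Each bit is flipped with probability $1/(2c)-2\xi$. By Hoeffding's inequality, the distance from the query to $X_i$ is less than $(1/(2c)-\xi)m$, except with probability $(16d)^{-2}$. Its distance to any given other dictionary string is more than $(1/2-\xi)m$, except with probability $2(16d)^{-2}$. So with probability at least $3/4$ the only valid answer is $X_i$, and Fact~\ref{fct:decode} applies.

We use Theorem~\ref{th:partition} with some $\ell\le\lceil\log d\rceil$. Then $\Lambda=\Oh(mw)$, and $\mu=\Gamma t/d$ for $\Gamma=\Lambda^{33}m^2w=(mw)^{\Oh(1)}$. If $\mu(r+1)>1$, then $t(r+1)>d/\Gamma$ and both claims hold. Suppose instead that $\phi_\ell(\mu)\ge1/(t\Lambda^{12\ell})$.

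Let $S$ be a set of size $\sigma2^m$ with $\sigma\le\mu$. By Lemma~\ref{lm:hyper}, all $\ell$ noisy copies of a uniform string lie in $S$ with probability $\|T_\rho\one_S\|_\ell^\ell\le\sigma^{\ell/\kappa}\le\sigma\mu^{\ell/\kappa-1}$. Summing over disjoint sets gives $\phi_\ell(\mu)\le\mu^{\ell/\kappa-1}$. Therefore $t\Lambda^{12\ell}(\Gamma t/d)^{\ell/\kappa-1}\ge1$. Solving for $t$, we get
\[
t\ \ge\ \frac{d^{1-\kappa/\ell}}{\Gamma\Lambda^{12\kappa}} .
\]
In the first case $\rho^2=16\xi^2=\Oh(1/\log d)$. We take $\ell=\lceil\log d\rceil$, so that $\kappa=\Oh(1)$ and $d^{\kappa/\ell}=\Oh(1)$. This gives $t\ge d/(mw)^{\Oh(1)}$. In the second case we take a constant $\ell$, so that $\Gamma\Lambda^{12\kappa}=d^{o(1)}$ and
\[
1-\kappa/\ell\ \ge\ 1-\rho^2-1/\ell\ =\ (2c-1)/c^2-1/\ell-o(1).
\]
The claim follows because $\ell$ can be an arbitrarily large constant.
\end{proof}

\begin{remark}\label{rm:tight}
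The proof of the first claim also applies to dictionary look-up with $k=\lfloor(1/2-\xi)m\rfloor$ mismatches. The exponent in the second claim is exact for the distribution used in the proof. Namely, for all constants $c>1$ and $\eps>0$, a data structure with redundancy $\Oh(1)$ decodes this noise with $d^{(2c-1)/c^2+2\eps+o(1)}$ probes (see Appendix~\ref{sec:appendix}).
\end{remark}

\begin{thebibliography}{99}

\bibitem{AGMRS}
Yaroslav Alekseev, Mika G\"o\"os, Konstantin Myasnikov, Artur Riazanov, and Dmitry Sokolov.
Sampling permutations with cell probes is hard. arXiv:2512.02724, 2025.

\bibitem{ALRW}
Alexandr Andoni, Thijs Laarhoven, Ilya Razenshteyn, and Erik Waingarten.
Optimal hashing-based time-space trade-offs for approximate near neighbors. In \emph{Proc. SODA}, 2017.

\bibitem{BR}
Omer Barkol and Yuval Rabani.
Tighter lower bounds for nearest neighbor search and related problems in the cell probe model. \emph{J. Comput. Syst. Sci.}, 64(4), 2002.

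\bibitem{BIL}
Chris Beck, Russell Impagliazzo, and Shachar Lovett.
Large deviation bounds for decision trees and sampling lower bounds for AC$^0$-circuits. In \emph{Proc. FOCS}, 2012.

\bibitem{BV}
Djamal Belazzougui and Rossano Venturini.
Compressed string dictionary look-up with edit distance one. In \emph{Proc. CPM}, 2012.

\bibitem{BSW}
Itai Benjamini, Oded Schramm, and David B. Wilson.
Balanced Boolean functions that can be evaluated so that every input bit is unlikely to be read. In \emph{Proc. STOC}, 2005.

\bibitem{BBM}
Jackson Bibbens, Levi Borevitz, and Samuel McCauley.
Space-efficient text indexing with mismatches using function inversion. arXiv:2604.01307, 2026.

\bibitem{CL}
Timothy Chan and Moshe Lewenstein.
Fast string dictionary lookup with one error. In \emph{Proc. CPM}, 2015.

\bibitem{Shearer}
Fan R. K. Chung, Ronald L. Graham, Peter Frankl, and James B. Shearer.
Some intersection theorems for ordered sets and graphs. \emph{J. Combin. Theory Ser. A}, 43(1), 1986.

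\bibitem{CGLQ}
Kai-Min Chung, Siyao Guo, Qipeng Liu, and Luowen Qian.
Tight quantum time-space tradeoffs for function inversion. In \emph{Proc. FOCS}, 2020.

\bibitem{CFS}
Vincent Cohen-Addad, Laurent Feuilloley, and Tatiana Starikovskaya.
Lower bounds for text indexing with mismatches and differences. In \emph{Proc. SODA}, 2019.

\bibitem{CGL}
Richard Cole, Lee-Ad Gottlieb, and Moshe Lewenstein.
Dictionary matching and indexing with errors and don't cares. In \emph{Proc. STOC}, 2004.

\bibitem{GM}
Anna G\'al and Peter Bro Miltersen.
The cell probe complexity of succinct data structures. \emph{Theor. Comput. Sci.}, 379(3), 2007.

\bibitem{GLSS}
Dmitry Gavinsky, Shachar Lovett, Michael Saks, and Srikanth Srinivasan.
A tail bound for read-$k$ families of functions. \emph{Random Struct. Algorithms}, 47(1), 2015.

\bibitem{GLS}
Pawe\l{} Gawrychowski, Gad M. Landau, and Tatiana Starikovskaya.
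Fast entropy-bounded string dictionary look-up with mismatches. In \emph{Proc. MFCS}, 2018.

\bibitem{Golynski}
Alexander Golynski.
Cell probe lower bounds for succinct data structures. In \emph{Proc. SODA}, 2009.

\bibitem{KR}
Tomasz Kociumaka and Jakub Radoszewski.
Space-efficient $k$-mismatch text indexes. In \emph{Proc. SODA}, 2026. arXiv:2510.26264.

\bibitem{McCauley}
Samuel McCauley.
Improved space-efficient approximate nearest neighbor search using function inversion. arXiv:2407.02468, 2024.

\bibitem{MP}
Marvin Minsky and Seymour Papert.
\emph{Perceptrons}. MIT Press, 1969.

\bibitem{ODonnell}
Ryan O'Donnell.
\emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{PTW08}
Rina Panigrahy, Kunal Talwar, and Udi Wieder.
A geometric approach to lower bounds for approximate near-neighbor search and partial match. In \emph{Proc. FOCS}, 2008.

\bibitem{PTW10}
Rina Panigrahy, Kunal Talwar, and Udi Wieder.
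Lower bounds on near neighbor search via metric expansion. In \emph{Proc. FOCS}, 2010.

\bibitem{Succincter}
Mihai P\u{a}tra\c{s}cu.
Succincter. In \emph{Proc. FOCS}, 2008.

\bibitem{PT}
Mihai P\u{a}tra\c{s}cu and Mikkel Thorup.
Higher lower bounds for near-neighbor and further rich problems. \emph{SIAM J. Comput.}, 39(2), 2009.

\bibitem{PV}
Mihai P\u{a}tra\c{s}cu and Emanuele Viola.
Cell-probe lower bounds for succinct partial sums. In \emph{Proc. SODA}, 2010.

\bibitem{SS}
Oded Schramm and Jeffrey E. Steif.
Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.}, 171(2), 2010.

\bibitem{Viola}
Emanuele Viola.
The complexity of distributions. \emph{SIAM J. Comput.}, 41(1), 2012.

\bibitem{WY}
Yaoyu Wang and Yitong Yin.
Certificates in data structures. In \emph{Proc. ICALP}, 2014.

\bibitem{Yu}
Huacheng Yu.
Nearly optimal static Las Vegas succinct dictionary. In \emph{Proc. STOC}, 2020. arXiv:1911.01348.

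\end{thebibliography}

\appendix
\section{Missing proofs}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lm:walk}]
Let $S$ be a non-empty set of size at most $2^s$. For a uniform $y\in\{-1,1\}^m$, write $y^x=\prod_{i:x_i=1}y_i$, and define
\[
g(y)=\frac1{|S|}\Bigl(\sum_{x\in S}y^x\Bigr)^2,\qquad \bar y=\frac1m\sum_{i=1}^m y_i .
\]
Then $0\le g\le|S|$ and $\E g=1$. We have $\bar y^{2k}=\E_{e_1,e_2}\,y^{e_1\oplus e_2}$, so by orthogonality of the functions $y^x$,
\[
\Pr[x\oplus e_1\in S,\ x\oplus e_2\in S]=2^{-m}\sum_{x',x''\in S}\Pr[e_1\oplus e_2=x'\oplus x'']=\frac{|S|}{2^m}\,\E[g\,\bar y^{2k}].
\]
For every integer $j\ge1$ we have $\E\bar y^{2j}\le(2j-1)!!/m^j\le(j/m)^j$. Let $p=\lfloor s/k\rfloor+1$. Jensen's inequality for the distribution with density $g$ gives
\[
\E[g\,\bar y^{2k}]\le\bigl(\E[g\,\bar y^{2kp}]\bigr)^{1/p}\le2^{s/p}(kp/m)^k\le(2(s+k)/m)^k .
\]
Summing over disjoint sets $S$ proves the lemma.
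\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:variants}]
We keep the noise from the proof of Theorem~\ref{th:mismatches}. In each case $2^m\le dV^{\Oh(1)}$. It suffices to check the hypothesis of Fact~\ref{fct:decode} and that $r=\Oh(d/\log^{k+4}d)$.

For the first case, take the smallest $m$ with $2^m\ge8dV^3$. A string of length $m$ within edit distance $k$ of the query is obtained from it by at most $k$ deletions followed by equally many insertions. There are at most $V\cdot V\cdot2^k\le V^3$ such strings. So $X_i$ is the only answer with probability at least $3/4$.

For the other two cases, take $2^m=\Theta(d\log^{k+4}d)$ and use the ordered variant. We have $H(\D)\ge md-\Oh(d^2/2^m)=md-\Oh(d/\log^{k+4}d)$. A memory of $md+d/\log^{k+4}d$ bits therefore has redundancy $\Oh(d/\log^{k+4}d)$. Since $H_q\le1$ for binary strings, this settles the second case.

In the third case the text is $X_1X_2\cdots X_d$, and the name of $X_i$ is its starting position. Consider any other window of length $m$. If the bits of the text were independent, the XOR of this window with $X_i$ would be uniform, even if the two overlap, because each successive bit of the XOR involves a new bit of the text. The two windows meet at most three dictionary strings, and requiring these to be distinct increases probabilities by a factor of at most two. Hence the pattern $X_i\oplus e$ has a second occurrence with probability at most $2mdV/2^m=o(1)$.
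\end{proof}

\begin{proof}[Proof of the upper bound in Remark~\ref{rm:tight}]
We combine the random caps of~\cite{ALRW} with the rank data structure of P\u{a}tra\c{s}cu~\cite{Succincter}, in the form described in~\cite[Section 1]{Yu}. In the cell-probe model, the latter stores a $d$-element subset of an ordered universe of size $2^m$ with redundancy $\Oh(1)$, and counts the elements below a given one by reading $m^{\Oh(1)}$ bits. With binary search, it lists the $j$ stored elements of any interval in $(j+1)m^{\Oh(1)}$ probes.

We may assume $\eps<1$. View strings as vectors in $\{-1,1\}^m$, and let $\eta=\sqrt{2(1-\eps)m\ln d}$. Choose $d$ uniformly random centres, independently of $\D$. The \emph{cap} of a centre $z$ is $\{x:\langle x,z\rangle\ge\eta\}$. Since $\eta=o(m)$ and $\eta=\omega(\sqrt m)$, the standard estimate of the binomial tail shows that a cap has density $e^{-(1+o(1))\eta^2/(2m)}=d^{-1+\eps+o(1)}$. We assign each string to the first cap that contains it, so a given string stays unassigned with probability $o(1)$. We order the universe so that the strings assigned to each cap form an interval, and store $\D$ in the rank data structure.

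Given a query $P=X_i\oplus e$, we visit every centre $z$ with $\langle P,z\rangle\ge\rho\eta-10\sqrt m$. We list the dictionary strings assigned to the visited centres and return the closest one. If $X_i$ is assigned to $z$, then $\langle P,z\rangle$ has mean at least $\rho\eta$ and variance at most $m$. By Chebyshev's inequality, $z$ is visited with probability at least $0.99$. So $X_i$ is returned with probability $0.99-o(1)$.

The query is independent of the centres. By Hoeffding's inequality, the expected number of visited centres is at most $d^{1-(1-\eps)\rho^2+o(1)}$. Given $X_i$, the query and the centres, each cap contains $d^{\eps+o(1)}$ other dictionary strings in expectation. The expected number of probes is thus at most $d^{1-\rho^2+2\eps+o(1)}$, where $1-\rho^2=(2c-1)/c^2-o(1)$. We stop the algorithm after ten times this number of probes, and fix centres for which it succeeds with probability at least $1/2$.
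\end{proof}

\end{document}
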